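\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\pbar}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\less}{\smallsetminus}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\MS}{\medskip}
\newcommand{\NI}{\noindent}
\newcommand{\er}{\hfill$\Diamond$}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{subsection}

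\title[The virtual count is attained]{The virtual count of curves is attained on symplectic Calabi--Yau $6$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Regularization theory replaces a moduli space of pseudoholomorphic curves of expected dimension zero by a signed count. We prove that on a symplectic Calabi--Yau $6$-manifold the cancellations in this count can be carried out geometrically: two homotopic embedded curves of opposite sign can be removed by a change of the tame almost complex structure that creates no curve of comparable area.

As a consequence, if the manifold is simply connected, then for every area bound there is a tame almost complex structure whose number of curves of genus $g$ in a class $A$ below the bound is the absolute value of the Gopakumar--Vafa invariant, whenever $g=0$ or $A$ is primitive. Moreover, Gromov--Witten invariants are the only obstruction to removing all curves below the bound.
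\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Virtual techniques were developed in the 1990s in order to extract invariants from moduli spaces of pseudoholomorphic curves that no choice of almost complex structure makes regular. In the form given to them by McDuff and Wehrheim \cite{MW}, they produce a virtual moduli cycle. This is a cobordism class of solution sets of abstractly perturbed equations, and in dimension zero it is a signed count. The count forces curves to exist, but the perturbed solutions are not themselves holomorphic, and cobordism discards every pair of solutions with opposite signs. So one has to ask how much geometry is lost. Can the actual moduli space be made as small as the virtual one, or are there curves that persist for every almost complex structure although the virtual count does not see them?

This paper answers the question for closed symplectic $6$-manifolds $(X,\om)$ with $c_1(X)=0$, where the expected dimension is zero in every genus and every class. A {\it $J$-curve} is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. Two embedded curves are {\it homotopic} if they have homotopic oriented parametrizations by the same surface.

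\MS\NI
{\bf Theorem A.} {\it Let $(X,\om)$ be a closed symplectic $6$-manifold with $c_1(X)=0$, and let $E>0$. There is an $\om$-tame almost complex structure $J$ with the following properties.
\begin{itemize}
\item The $J$-curves of area at most $E$, of all genera, are finite in number, embedded, pairwise disjoint, and regular.
\item Any two of them that are homotopic have the same sign.
\end{itemize}}

\MS
The first property holds for generic $J$ by \cite{We,DW1}. The second is new, and comes from the cancellation result in Theorem~\ref{thm:cancel}. If $X$ is simply connected, then curves of the same genus and homology class are homotopic, and we obtain exact counts. We write $\GW_{g,A}$ for the Gromov--Witten invariants of $X$ and $n_{g,A}$ for the Gopakumar--Vafa invariants that they determine \cite{GV,IP}.

\MS\NI
{\bf Theorem B.} {\it Suppose in addition that $X$ is simply connected.
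\begin{enumerate}
\item The structure $J$ in Theorem A can be chosen so that, for every $A\in H_2(X)$ with $0<\om(A)\le E$, the number of $J$-curves of genus $g$ in class $A$ is exactly $|n_{g,A}|$ whenever $g=0$ or $A$ is primitive.
\item There is an $\om$-tame $J$ without curves of area at most $E$ if and only if $\GW_{g,A}=0$ for all $g$ and all $A$ with $0<\om(A)\le E$. The same holds for curves and invariants of genus zero.
\end{enumerate}}

\MS
For example, let $n_d=2875,\ 609250,\ 317206375,\ldots$ be the genus zero Gopakumar--Vafa invariants of the quintic threefold. Then for each $D$ the quintic carries a tame almost complex structure with precisely $|n_d|$ rational curves of each degree $d\le D$, all smooth and pairwise disjoint. For the generic integrable structure, even finiteness of the number of rational curves is Clemens' conjecture, and nodal curves are known to enter the invariants; see \cite[Chapter~9]{CK}.

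\MS\NI
{\bf Extensions:}
Three limitations should be kept in mind. The structure $J$ depends on $E$. It is tame, and we do not claim that it can be chosen compatible. Finally, if $g\ge1$ and $A$ is not primitive, then $n_{g,A}$ includes contributions from covers of curves of smaller area. In this case Theorem~A removes all cancellation between the embedded curves in class $A$, but does not identify their number with $|n_{g,A}|$.

\MS\NI
{\bf Organization:}
Section~\ref{s:issues} introduces the local model of a cancelling pair and explains the difficulties in using it. Section~\ref{s:thin} gives three ways to make large changes of $J$ on thin sets without creating curves. These are used in Section~\ref{s:slab} to implant the model in $X$. Section~\ref{s:cancel} carries out the cancellation, and Section~\ref{s:count} proves Theorems~A and~B. Virtual techniques enter only in \S\ref{ss:B}, where the counts are identified.

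\subsection{Background, outlook, and relation to other work}\hspace{1mm}

\smallskip\NI
{\bf Background:}
The search for a geometric meaning of virtual counts goes back to Taubes' work in dimension four \cite{T}. In dimension six, Zinger \cite{Z} and Doan--Walpuski \cite{DW2} identified the Gopakumar--Vafa invariants of primitive classes with signed counts of embedded curves. Ionel--Parker \cite{IP} proved integrality in all classes by deforming clusters of curves to standard ones. Wendl \cite{We} proved that generic structures are super-rigid, and Bai--Swaminathan \cite{BS} studied the resulting wall crossings. In all of this work the curves are counted with signs, and pairs are created or destroyed wherever a generic path of structures happens to dictate. We know of no earlier result that removes a prescribed pair.

\smallskip\NI
{\bf Motivations:}
The discussion in \cite[\S2]{MW} contrasts geometric regularization, which varies $J$ and retains holomorphic curves, with abstract regularization, which allows far more perturbations. Theorem~B shows that, for the counts in question, varying $J$ already realizes the smallest solution set that the virtual count permits.

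\smallskip\NI
{\bf Relations:}
Our strategy is modelled on the cancellation of critical points in the h-cobordism theorem \cite{Mi}. The rescaling argument of \S\ref{ss:rigid} is due to Taubes, and its formulation in terms of currents to Doan--Walpuski \cite{DW1}. The reflection argument of \S\ref{ss:reflect} is a version of Alexander's continuation theorem \cite{Al}. We also use Gromov's h-principle for symplectic immersions and his convex integration lemma \cite{Gr,EM}. The new ingredients are the local model, the control of thin modifications, and the use of nowhere analytic surfaces to prevent new curves from forming.

\smallskip\NI
{\bf Outlook:}
The natural next question concerns moduli spaces of positive dimension. There the virtual moduli cycle is a cobordism class of manifolds, and one would like to realize surgeries on it by changes of $J$. We treat only the case of dimension zero.

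\section{Issues in the cancellation of holomorphic curves}\label{s:issues}

\subsection{Conventions}\label{ss:conv}
From now on $(X,\om)$ is as in Theorem~A and has a fixed Riemannian metric. Almost complex structures on $X$ are smooth and $\om$-tame. A family of them is {\it uniformly tame} if its values lie in a compact subset of the bundle of tame structures.

We interpolate between structures in the Cayley chart $J\mapsto (J+J_*)^{-1}(J-J_*)$. For compatible $J_*$ this identifies the tame structures with an open ball, so convex combinations are tame. The conditions that a submanifold or a projection be holomorphic are linear in this chart, provided that $J_*$ satisfies them.

An embedded $J$-curve $C$ of genus $g$ has a normal bundle of complex rank $2$ and degree $2g-2$. This bundle carries a real linear Cauchy--Riemann operator $D_C$ of index zero, determined by the $1$-jet of $J$ along $C$. The curve is {\it regular} if $D_C$ is invertible. Its {\it sign} is then $+1$ or $-1$ according to the parity of the number of noninvertible operators on a generic path from $D_C$ to an invertible complex linear operator. This is the orientation of $C$ as a point of the moduli space; see \cite[Appendix~A]{MS}.

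\subsection{The model of a cancelling pair}\label{ss:model}
Let $(\Si,j)$ be a closed Riemann surface with a K\"ahler metric and canonical bundle $K$. Define the nowhere vanishing $(1,1)$-form $\Omega$ by $\pbar\p f=(\Delta f)\,\Omega$, where $\Delta\le0$ is the Laplacian. Let $\pi:\Nn\to\Si$ be the total space of $\C\oplus K$, with fiber coordinates $t=x+iy$ and $\xi$. We identify $\{y=0,\ \xi=0\}$ with $\Si\times\R$, call the surfaces $\Si_x=\Si\times\{x\}$ the {\it leaves}, and set $W=\Si\times[0,1]$.

For a real function $\theta$ on $\Nn$, let $J_\theta$ be the almost complex structure such that $\pi$ is holomorphic, the fibers have their linear complex structure, and a local section $(t,\xi)$ is holomorphic exactly when
\begin{equation}\label{eq:CR}
\pbar t=\ov\xi,\qquad \pbar\xi=(\theta-iy)\,\Omega .
\end{equation}
Equivalently,
\begin{equation}\label{eq:Lap}
\xi=\p\,\ov t,\qquad \Delta x=\theta,\qquad \Delta y=y .
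\end{equation}
Fix $\de>0$ so small that
\begin{equation}\label{eq:delta}
2\de\,\osc f<\|\Delta f\|_{L^\infty}\qquad\text{for all nonconstant } f:\Si\to\R,
\end{equation}
and set $\theta_0=\de\,x(1-x)$. Note that \eqref{eq:delta} makes $\de$ smaller than the first positive eigenvalue of $-\Delta$.

\begin{lemma}\label{le:model}
\begin{enumerate}
\item At points of $\Si\times\R$, the form $dt$ is complex linear for every $J_\theta$, and $\Si\times\R$ is totally real exactly where $\theta\ne0$.
\item The leaves $\Si_0$ and $\Si_1$ are regular $J_{\theta_0}$-curves of opposite sign.
\item If $\theta<0$ on $\Si\times\R$, then $\pi$ has no $J_\theta$-holomorphic section.
\end{enumerate}
\end{lemma}

\begin{proof}
At points of $\Si\times\R$ we have $J_\theta v=jv+\theta\nu(v)$ for $v\in T\Si$, where $\nu:T\Si\to K$ is a fixed antilinear isomorphism. This proves (i).

The normal operators of $\Si_0$ and $\Si_1$ are the operators $D^{\de}$ and $D^{-\de}$ in the family
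$$
D^\tau(t,\xi)=\bigl(\pbar t-\ov\xi,\ \pbar\xi-(\tau x-iy)\Omega\bigr).
$$
The kernel of $D^\tau$ is given by $\Delta x=\tau x$ and $\Delta y=y$. For $|\tau|\le\de$ it is trivial unless $\tau=0$, when it consists of the constants $x$. The crossing at $\tau=0$ is transverse, since $(0,\Omega)$ is not in the image of $D^0$ by Stokes' theorem. This proves (ii).

In (iii), a holomorphic section has $y=0$ by \eqref{eq:Lap}. At a minimum of $x$ we then have $\xi=\p x=0$, so that $\Delta x=\theta<0$ there. This is impossible.
\end{proof}

The point of (iii) is that it places no condition on $\theta$ away from $\Si\times\R$. Thus the pair in (ii) can be cancelled inside $\Nn$ by changing $\theta_0$ in an arbitrarily thin neighbourhood of $W$.

\subsection{The difficulties}
To use the model in $X$ we must deal with three issues.

\MS\NI
{\bf Size of the perturbation:}
Two given curves may be far apart, and the surfaces in an isotopy between them far from holomorphic. So the change of $J$ is large in $C^0$ and cannot be handled by an implicit function theorem. We confine it to thin neighbourhoods and study the limits of curves as these shrink.

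\MS\NI
{\bf Curves that leave the neighbourhood:}
Such a limit may consist of part of a leaf together with a holomorphic curve that has boundary on this leaf. We exclude this by arranging that $J$ is integrable near $W$, with $W$ real analytic, while no leaf contains an analytic arc.

\MS\NI
{\bf Total reality:}
Implanting the model requires an isotopy whose trace is embedded and totally real. In dimension six neither property is generic, and there is an integer obstruction to achieving both by a graphical corrugation. We remove it by changing $J$ near finitely many points.

\section{Thin modifications of almost complex structures}\label{s:thin}

\subsection{Limits of curves}
A {\it cycle} is a compactly supported integral $2$-current $T$ without boundary. We denote its oriented unit tangent $2$-vector by $\vec T$, and its {\it area} is $T(\om)$. For $c>0$ we call $T$ {\it $c$-positive} if $\om(\vec T)\ge c$ almost everywhere. We call it {\it $J$-positive} on a set if $\vec T$ is a $J$-complex line with its complex orientation almost everywhere on that set. Curves for a uniformly tame family are $c$-positive with a uniform $c$.

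\begin{lemma}\label{le:cpt}
Let $T_k$ be $c$-positive cycles of bounded area in a compact subset of a symplectic manifold. Then a subsequence converges weakly to a $c$-positive cycle $T$, and the following hold.
\begin{enumerate}
\item The supports of $T_k$ converge to $\spt T$ in the Hausdorff metric.
\item For almost every $p\in\spt T$, the vector $\vec T(p)$ lies in the convex cone $\Gamma_p$ generated by the limits of $\vec T_k(p_k)$ with $p_k\to p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mass of $T_k$ is at most $c^{-1}T_k(\om)$, so the compactness theorem of Federer--Fleming \cite{FF} gives a limit $T$. A continuous $2$-form that is strictly positive on $\Gamma_p\less\{0\}$ is nonnegative on $\vec T_k$ near $p$ for large $k$, and hence on $\vec T$ near $p$. At Lebesgue points of $\vec T$ this gives (ii), which implies that $T$ is $c$-positive.

Let $m(\rho)$ be the mass of $T_k$ in the $\rho$-ball about a point of its support. Since $\om$ is exact on small balls, $c$-positivity and the isoperimetric inequality give $m\le C(m')^2$. Hence $m(\rho)\ge\rho^2/4C$ for small $\rho$, uniformly in $k$. By $c$-positivity a bound of this form passes to $T$, and (i) follows.
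\end{proof}

Two consequences will be used constantly. First, if $T_k$ is $J_k$-positive on an open set where $J_k\to J$ locally uniformly, then $T$ is $J$-positive there, by (ii) and Wirtinger's inequality. Second, a $c$-positive cycle is automatically $J$-positive on any embedded $J$-curve, because its tangent planes agree almost everywhere with those of the curve.

We also need the following regularity theorem. It is due to King \cite{Ki} in the integrable case, and to Rivi\`ere--Tian \cite{RT} and De~Lellis--Spadaro--Spolaor \cite{DSS} in general; see \cite{DW1} for this formulation.

\begin{theorem}\label{thm:reg}
A $J$-positive cycle is a finite sum of $J$-curves with positive integer multiplicities. If $J$ is integrable, then a closed $J$-positive integral $2$-current on an open set is an analytic curve with positive multiplicities.
\end{theorem}

\subsection{Rigid structures}\label{ss:rigid}
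We call a Cauchy--Riemann operator over $C$ {\it $m$-rigid} if its pullback under every holomorphic branched cover of $C$ of degree at most $m$ is injective.

\begin{defn}
A structure $J$ is {\bf $E$-rigid} if the $J$-curves of area at most $E$ are embedded and pairwise disjoint, and $D_C$ is $m$-rigid whenever $m\,\om(C)\le E$. We denote the union of these curves by $Z_E(J)$.
\end{defn}

In the next lemma we identify a neighbourhood of $C$ with a neighbourhood of the zero section in its $\om$-orthogonal bundle $N$, and write $r$ for the fiber norm.

\begin{lemma}\label{le:rescale}
Let $(J_s)_{s\in[0,1]}$ be a smooth family of structures near an embedded surface $C$, for each of which $C$ is holomorphic with $m$-rigid normal operator $D_s$. Let $J^k$ be structures for which $C$ is holomorphic, and suppose that either
$$
J^k\to J_0\ \text{ in } C^\infty,\qquad\text{or}\qquad J^k=J_{s_k(r)}\ \text{ with }\ \sup|r\,s_k'(r)|\to0 .
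$$
Then there is no sequence of $J^k$-curves $C_k\ne C$ of area at most $m\,\om(C)$ such that $r_k:=\max_{C_k}r\to0$.
\end{lemma}

\begin{proof}
Dilate the fibers by $1/r_k$. Under these dilations $J_s$ converges, uniformly in $s$ and on compact sets, to its linearization $L_s$ along $C$. This is the structure on $N$ for which the projection is holomorphic, the fibers are linear, and the holomorphic sections are the solutions of $D_s\zeta=0$. Along a subsequence, the dilated $J^k$ therefore converge locally uniformly on $N\less C$ to $L_s$ for a single value of $s$. In the second case this holds because $s_k(r_k\rho)-s_k(r_k)\to0$ locally uniformly in $\rho>0$.

On $\{r\le2\}$ the dilated structures are uniformly tamed by the sum of a closed fiberwise symplectic form and a large multiple of the pullback of $\om|_C$. The dilated curves have degree at most $m$ over $C$, and so have bounded area. By Lemma~\ref{le:cpt} they subconverge to a cycle whose support meets $\{r=1\}$. This cycle is $L_s$-positive both off $C$ and on $C$. By Theorem~\ref{thm:reg} it contains an $L_s$-curve other than $C$. That curve cannot lie in a fiber, so it defines a nonzero kernel element of $D_s$ on a cover of degree at most $m$, contrary to assumption.
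\end{proof}

\begin{lemma}\label{le:stable}
An $E$-rigid structure $J$ has finitely many curves of area at most $E$. If $J'$ is sufficiently $C^\infty$-close to $J$, then its curves of area at most $E$ are exactly their small deformations.
\end{lemma}

\begin{proof}
Let $J^k\to J$, and let $C_k$ be $J^k$-curves of area at most $E$. A limit cycle is $J$-positive and has connected support. Hence it is $mC$ for a single $J$-curve $C$ with $m\,\om(C)\le E$. Since $C$ is regular, it deforms to a $J^k$-curve, which we move back to $C$ by diffeomorphisms tending to the identity. By Lemma~\ref{le:rescale}, $C_k$ is this deformation for large $k$. Taking $J^k=J$ gives finiteness, and the general case gives the second claim.
\end{proof}

\begin{lemma}\label{le:remove}
Let $J$ be $E$-rigid and let $S\subset X\less Z_E(J)$ be compact. Let $J^k$ be uniformly tame and equal to $J$ outside neighbourhoods shrinking to $S$. Suppose that no limit of $J^k$-curves of area at most $E$ has mass on $S$. Then for large $k$ the structure $J^k$ is $E$-rigid with $Z_E(J^k)=Z_E(J)$. In particular, this conclusion holds whenever $S$ is finite.
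\end{lemma}

\begin{proof}
Every limit is $J$-positive, and hence supported in $Z_E(J)$. So for large $k$ all $J^k$-curves of area at most $E$ lie in a neighbourhood of $Z_E(J)$ on which $J^k=J$.
\end{proof}

\subsection{Modifications along a curve}
We first show that the sign is the only deformation invariant of a regular curve.

\begin{lemma}\label{le:chambers}
The invertible real linear Cauchy--Riemann operators on $\C\oplus K\to\Si$ with a given sign form a nonempty path connected set.
\end{lemma}

\begin{proof}
Both signs occur by Lemma~\ref{le:model}~(ii). We use the Sard--Smale theorem with zeroth order terms $A$ as parameters. A nonzero element of a kernel or cokernel is nonzero on an open dense set, by unique continuation. This gives surjectivity of the universal linearizations in the first step below, also when a condition at a point is imposed. It also shows that, near an operator with one-dimensional kernel, the noninvertible operators form a smooth hypersurface which separates the two signs.

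Given an invertible operator, choose a generic path $D_s$ from it to one of the opposite sign. The pairs $(s,[\eta])$ with $\eta\ne0$ and $D_s\eta=0$, taken up to real scaling of $\eta$, form a manifold of dimension $0$. The triples $(s,[\eta],z)$ that also satisfy $\eta(z)=0$ form a manifold of dimension $2-4<0$. So at the first noninvertible operator on the path, the kernel is spanned by a nowhere vanishing section $\eta$.

It now suffices to join any two operators of this last kind by a path of operators with one-dimensional kernel, since such a path can be pushed off the hypersurface to the side with the given sign. Join their kernel elements by nowhere vanishing sections $\eta_s$. This is possible because $S^3$ is $2$-connected. Take any path of operators, and subtract zeroth order terms to arrange that $D_s\eta_s=0$.

We perturb this path by terms $A_s$ with $A_s\eta_s=0$. A kernel element $\zeta\notin\R\eta_s$ is pointwise independent of $\eta_s$ over $\R$ on an open dense set. Indeed, if $\zeta=h\eta_s$ on an open set with $h$ real, then $\pbar h=0$, so $h$ is locally constant and $\zeta\in\R\eta_s$ by unique continuation. Thus these perturbations again suffice for transversality. On a complement of $\R\eta_s$ the operator $D_s$ has index $-1$. So the pairs $(s,[\zeta])$ with $\zeta$ a nonzero kernel element in this complement form a manifold of dimension $-1$, and generically $\ker D_s=\R\eta_s$ for all $s$.
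\end{proof}

\begin{prop}\label{prop:normal}
Let $J$ be $E$-rigid and let $C$ be a $J$-curve with $E/2<\om(C)\le E$. Let $J_1$ be a tame structure near $C$ for which $C$ is holomorphic and regular, with the same sign as for $J$. Then there is an $E$-rigid $J'$ with $Z_E(J')=Z_E(J)$ that equals $J_1$ near $C$ and equals $J$ outside an arbitrarily small neighbourhood of $C$.
\end{prop}

\begin{proof}
Join $J$ to $J_1$ near $C$ by a segment of tame structures for which $C$ is holomorphic. By adding terms that vanish along $C$, we can add any zeroth order term to the normal operators. Among the pairs consisting of a point of the segment and such a term, those that give an invertible operator of the correct sign form an open set. Its fibers over the segment are nonempty and connected by Lemma~\ref{le:chambers}. So this set is connected, and we obtain a smooth path $(J_s)$ of tame structures near $C$, from $J_0=J$ to $J_1$, along which $C$ is holomorphic and regular.

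Choose cutoff functions with
\begin{equation}\label{eq:slow}
s_k(r)=1\ \text{ near } r=0,\qquad s_k(r)=0\ \text{ for } r\ge 1/k,\qquad \sup|r\,s_k'(r)|\to0 ,
\end{equation}
and set $J^k=J_{s_k(r)}$. A limit of $J^k$-curves of area at most $E$ is $J$-positive both off $C$ and on $C$, so it is supported on one $J$-curve. If this curve is not $C$, then the approximating curves are $J$-curves. If it is $C$, then its multiplicity is one since $2\om(C)>E$, and the approximating curves equal $C$ by Lemma~\ref{le:rescale}. So $J'=J^k$ will do for large $k$.
\end{proof}

\subsection{Modifications along a totally real submanifold}

\begin{prop}\label{prop:real}
Let $J$ be $E$-rigid, let $Q\subset X$ be a submanifold, and let $S\subset Q\less Z_E(J)$ be compact. Let $(J_s)_{s\in[0,1]}$ be a smooth family of tame structures on a tubular neighbourhood of $Q$, such that $J_0=J$, such that $J_s=J$ over $Q\less S$, and such that $Q$ is totally real for every $s$. Then there is an $E$-rigid $J'$ with $Z_E(J')=Z_E(J)$ that equals $J_1$ near $Q$ and equals $J$ outside an arbitrarily small neighbourhood of $S$.
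\end{prop}

\begin{proof}
Let $r$ be the fiber norm of the tubular neighbourhood, let $\phi=r^2$, and let $J^k=J_{s_k(r)}$ with $s_k$ as in \eqref{eq:slow}. At points of $Q$ we have
\begin{equation}\label{eq:levi}
-d(d\phi\circ J_s)(v,J_sv)=\operatorname{Hess}\phi\,(v,v)+\operatorname{Hess}\phi\,(J_sv,J_sv),
\end{equation}
which is positive for $v\neq 0$ by total reality. Set $\beta_k=-d\phi\circ J^k$. The derivative of the cutoff contributes a term $O(r|s_k'|)$ to $d\beta_k$. Hence $d\beta_k(v,J^kv)\ge c|v|^2$ on a fixed neighbourhood of $S$ for large $k$.

Let $\chi\ge0$ be supported in this neighbourhood and equal to $1$ near $S$. For $\rho>0$ and $0<\alpha<\frac12$ we compute
$$
d\bigl(\chi(\phi+\rho^2)^{-\alpha}\beta_k\bigr)
=(\phi+\rho^2)^{-\alpha}\Bigl(\chi\,d\beta_k-\alpha\chi\,\frac{d\phi\wedge\beta_k}{\phi+\rho^2}+d\chi\wedge\beta_k\Bigr).
$$
Since $|d\phi|,|\beta_k|\le Cr$, the first term dominates the second on complex lines once $\alpha$ is fixed sufficiently small, and the third term contributes a bounded form. Integrating over a $J^k$-curve $C_k$ of area at most $E$ gives $\int_{C_k}\chi(\phi+\rho^2)^{-\alpha}\le C$, uniformly in $k$ and $\rho$. So $C_k$ has mass at most $C\rho^{2\alpha}$ in $\{\chi=1,\ r\le\rho\}$. Therefore no limit has mass on $S$, and Lemma~\ref{le:remove} applies.
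\end{proof}

\section{Implanting the model}\label{s:slab}

\subsection{Slabs and model coordinates}\label{ss:coord}

\begin{defn}
A {\bf slab} is an embedding of $W=\Si\times[0,1]$ into $X$ such that $\om$ is positive on the leaves. {\bf Model coordinates} for a slab are an extension to an embedding of a neighbourhood of $W\subset\Nn$, such that $J_\theta$ is $\om$-tame near $W$ for all functions $\theta$ with $|\theta|\le2\de$.
\end{defn}

Model coordinates always exist. Choose a field $\p_y$ along $W$ that is $\om$-orthogonal to the leaves, with $L:=\om(\p_x,\p_y)>0$. Let $N'$ be the $\om$-orthogonal complement of $TW+\R\p_y$. Since $c_1(X)=0$, this bundle has the same degree as $K$, so there is an orientation preserving isomorphism $\kappa:K\to N'$. Let $e$ be the $\om$-orthogonal projection of $\p_x$ to the leaf. For $v=v_1+a\p_x+b\p_y+\kappa w$ with $v_1\in T\Si$ we find
$$
\om(v,J_\theta v)=\om(v_1+ae,\,jv_1-be)+L(a^2+b^2)+(\det\kappa)\bigl(|w|^2+\theta B(w,v_1)\bigr),
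$$
where $B$ is a fixed bilinear form. This is positive for $|\theta|\le 2\de$ precisely when $L$ exceeds a pointwise lower bound and $\det\kappa$ is below a pointwise upper bound. In particular, once $\p_y$ is chosen, the admissible $\kappa$ at a point form a space homotopy equivalent to $S^1$.

\begin{lemma}\label{le:circle}
Let $\Pi$ be a $3$-plane in a symplectic vector space $(V^6,\om)$ with $\om|_\Pi\ne0$. The space $\Tt$ of tame complex structures for which $\Pi$ is totally real is homotopy equivalent to $S^1$. For $\Pi=T_pW$ and fixed $\theta\ne0$ with $|\theta|\le 2\de$, the map $\kappa\mapsto J_\theta$ is a homotopy equivalence from the space of admissible $\kappa$ to $\Tt$.
\end{lemma}

\begin{proof}
The Hermitian form $i\om(v,\ov w)$ on $V_\C$ has signature $(3,3)$. Taking $(-i)$-eigenspaces identifies tame structures with maximal positive subspaces $\Lambda$, and $\Pi$ is totally real if and only if $\Lambda\cap\Pi_\C=0$.

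Let $n$ be the null line of $\Pi_\C$. The image $\Lambda'$ of $\Lambda\cap n^\perp$ in $n^\perp/n$ is a maximal positive subspace for a form of signature $(2,2)$. The stabilizer of $n$ in $U(3,3)$ acts transitively on the subspaces $\Lambda$ and on the subspaces $\Lambda'$. Hence $\Lambda\mapsto\Lambda'$ is a fiber bundle between contractible manifolds, and its fibers are contractible.

The condition on $\Lambda$ says that $\Lambda'$ meets the signature $(1,1)$ subspace $\Pi_\C/n$ trivially. In a suitable basis, $\Lambda'$ is the graph of a $2\times2$ matrix $F$ with $\|F\|<1$, and the condition reads $F_{21}\ne0$. This set retracts linearly onto a punctured disc, which proves the first claim.

For the second, the complex determinant of a basis of $\Pi$ defines a map $\Tt\to\C^*$, after trivializing the determinant line over the contractible space of all tame structures. It winds once when $\kappa$ is rotated once. So this rotation generates $\pi_1(\Tt)$.
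\end{proof}

\subsection{Construction of a standard slab}
We use two results of Gromov; see \cite[\S3.4.2, \S2.4]{Gr} and \cite[Chapters~16, 17]{EM}.

\begin{itemize}
\item[(G1)] Two homotopic symplectic immersions of a closed surface in $X$ are, up to reparametrization, connected through symplectic immersions. This is the parametric h-principle for isosymplectic immersions. The formal data present no obstruction, since $Sp(6)/Sp(4)\simeq S^5$.
\item[(G2)] Let $H$ be a vector bundle over $\Si\times I$, where $I$ is a compact interval, pulled back from $\Si$. Let $\mathcal R\subset H$ be an open set whose fibers are connected and have the whole fiber of $H$ as convex hull. Suppose that $\mathcal R$ contains a section vanishing near $\Si\times\p I$. Then there are a compact set $\mathcal R_0\subset\mathcal R$ and sections $w$, vanishing near $\Si\times\p I$, such that $\p_xw\in\mathcal R_0$ while $w$ and its derivatives along $\Si$ are arbitrarily small.
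\end{itemize}

\begin{prop}\label{prop:slab}
Let $J$ be $E$-rigid, and let $C_0,C_1$ be homotopic $J$-curves of opposite sign with area in $(E/2,E]$. Set $Z'=Z_E(J)\less(C_0\cup C_1)$. Then there are
\begin{itemize}
\item an $E$-rigid $J'$ with $Z_E(J')=Z_E(J)$ and $J'=J$ near $Z'$, and
\item a slab in $X\less Z'$ with boundary $C_0\cup C_1$, together with model coordinates,
\end{itemize}
such that $J'=J_{\theta_0}$ on a neighbourhood of $W$.
\end{prop}

\begin{proof}
We change $J$ and the slab several times without changing the notation.

\MS\NI
{\bf Step 1:} {\it There is a slab in $X\less Z'$ with boundary $C_0\cup C_1$.}

\smallskip
The normal bundle of $C_0$ has a nowhere vanishing section. Pushing along it gives a short slab $W_0$ from $C_0$ to a parallel copy $C'$. By (G1), $C'$ is connected to $C_1$ through symplectic immersions. Since $2+2+1<6$, after a small perturbation these are embeddings that avoid $C_0$. This isotopy of surfaces is induced by a Hamiltonian isotopy supported in $X\less C_0$. (Take Hamiltonians that vanish on the moving surface, with normal derivative determined by its velocity.) The image of $W_0$ under the time one map is a slab from $C_0$ to $C_1$. Since $3+2<6$, a small perturbation makes it disjoint from $Z'$.

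\MS\NI
{\bf Step 2:} {\it We may assume that $J=J_{\theta_0}$ near $\Si_0\cup\Si_1$.}

\smallskip
Reverse the direction of the slab if necessary, so that the signs of its ends agree with those in Lemma~\ref{le:model}~(ii). Then choose model coordinates and apply Proposition~\ref{prop:normal} at both ends.

\MS
Fix a compact interval $I\subset(0,1)$ such that $J=J_{\theta_0}$ near $\Si_x$ for all $x\in[0,1]$ outside the interior of $I$. Until Step~5 all changes take place over the interior of $I$. Complex lines have codimension $4$ among the $2$-planes in $\R^6$, so after a small perturbation of the slab the leaves $\Si_x$ with $0<x<1$ are totally real. Over $\Si\times I$ we then have bundles
$$
P:=(T\Si+JT\Si)/T\Si\ \subset\ N:=TX/T\Si
$$
of real ranks $2$ and $4$. For $v\in N$, the space $T\Si\oplus\R v$ is a totally real $3$-plane if and only if $v\notin P$.

\MS\NI
{\bf Step 3:} {\it After changing $J$ near finitely many points, there is a section $\sigma$ of $N$, equal to $\p_x$ near $\Si\times\p I$, which never lies in $P$ and is never a negative multiple of $\p_x$.}

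\smallskip
The complex determinant identifies $N/P$ with $\det_\C(TX,J)$. The structure $J_{\theta_0}$ is homotopic to $J$ relative to $\Si\times\p I$, and its determinant line is trivialized over all of $\Si\times I$ by a basis of $TW$. Hence $\p_x$ extends from a neighbourhood of $\Si\times\p I$ to a section $\sigma$ that never lies in $P$. A generic such section is a negative multiple of $\p_x$ at only finitely many points.

Near such a point $p$, identify $N$ symplectically with $\C^2$, regarded as the $\om$-orthogonal complement of $T\Si$. Let $B\subset W$ be a small ball about $p$. The complement of a point in $S^3$ is contractible. So there is a map $\gamma:B\to SU(2)$, equal to the identity near $\p B$, such that $\gamma\sigma$ is nowhere a negative multiple of $\p_x$. Let $\gamma$ act trivially on $T\Si$, and replace $(J,\sigma)$ on $B$ by $(\gamma J\gamma^{-1},\gamma\sigma)$. This preserves tameness, as well as the total reality of $T\Si\oplus\R\sigma$. By convexity the new structure extends to a small ball in $X$. These modifications are uniformly tame as $B$ shrinks, so by Lemma~\ref{le:remove} they do not change $Z_E(J)$ when $B$ is small.

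\MS\NI
{\bf Step 4:} {\it The slab may be assumed totally real for $0<x<1$.}

\smallskip
By Step 3 there is a section $\lambda$ of $N^*$ with $\lambda(\p_x)=1$ and $\lambda(\sigma)>0$. Rescale $\sigma$ so that $\lambda(\sigma)=1$. Then $H=\ker\lambda$ is a normal bundle of $W$, and
$$
\mathcal R=\{w'\in H \mid \p_x+w'\notin P\}
$$
is open and contains the section $\sigma-\p_x$. Each of its fibers is either $\R^3$ or the complement of a line in $\R^3$. Apply (G2), and replace the slab by the graph of $w$ in a tubular neighbourhood. The graph is embedded and avoids $Z'$. Its leaves are $C^1$-close to the old ones, so they are symplectic. It is totally real because $\p_xw$ stays in the compact set $\mathcal R_0$.

\MS\NI
{\bf Step 5:} {\it We may assume that $J=J_{\theta_0}$ near $W$.}

\smallskip
Extend $\p_y$ from the ends over the new slab, as in \S\ref{ss:coord}. Over $\Si\times I$, the structure $J$ is a section of the bundle with fiber $\Tt$, and near $\Si\times\p I$ it is the structure $J_{\theta_0}$ determined by the given $\kappa$. By Lemma~\ref{le:circle} we can extend $\kappa$ over $\Si\times I$ so that $J$ and $J_{\theta_0}$ are homotopic as sections of this bundle, relative to the boundary. Extend these data to model coordinates that agree with the old ones near the ends. Using the Cayley chart, extend the homotopy to a family $(J_s)$ of tame structures near $W$, from $J$ to $J_{\theta_0}$, that is constant near the ends. Now apply Proposition~\ref{prop:real} with $Q=\Si\times(0,1)$.
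\end{proof}

\section{Cancellation in a standard slab}\label{s:cancel}

In this section $J$ is $E$-rigid and equals $J_{\theta_0}$ near a slab $W$, as in the conclusion of Proposition~\ref{prop:slab}. We write $W^\circ=\Si\times(0,1)$.

\subsection{Nowhere analytic leaves}\label{ss:reflect}

\begin{lemma}\label{le:sharp}
There is an integrable complex structure $J^\sharp$ near $W^\circ$ such that
\begin{enumerate}
\item $J^\sharp=J$ at all points of $W^\circ$, and $\pi$ is $J^\sharp$-holomorphic;
\item $W^\circ$ is real analytic for $J^\sharp$, and no leaf contains a nonconstant real analytic arc.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a smooth function $f:\Si\to\R$ that is not analytic along any nonconstant analytic arc. Let $G^1\subset G^2\subset\cdots$ be the Gevrey classes, where $G^1$ is the analytic class. They are preserved by sums and by analytic changes of variable. By the Baire category theorem there are functions $f_i\in G^{i+1}(\R)$ that belong to $G^i$ on no interval. Take an analytic embedding $(w_1,\dots,w_\ell):\Si\to\R^\ell$ and set $f=\sum_i f_i\circ w_i$. Given a nonconstant analytic arc, let $i$ be the largest index such that $w_i$ is nonconstant on it. If $f$ were analytic along the arc, then $f_i$ would belong to $G^i$ on an interval. So $f$ has the required property.

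Give $W^\circ$ the analytic structure in which the projection to $\Si$ and the function $x-f$ are analytic coordinates. Then no leaf contains a nonconstant analytic arc. Let $W_\C$ be a complexification of $W^\circ$. The analytic map $\pi:W^\circ\to\Si$ extends to a holomorphic submersion $\pi_\C:W_\C\to\Si$ near $W^\circ$.

Since $W^\circ$ is totally real and has half the dimension of $X$, the identity of $TW^\circ$ extends uniquely to a complex linear isomorphism from $TW_\C|_{W^\circ}$ to $(TX|_{W^\circ},J)$. This isomorphism intertwines $d\pi_\C$ and $d\pi$, because both are complex linear and they agree on $TW^\circ$. So it is the differential of a diffeomorphism between neighbourhoods of $W^\circ$ that intertwines $\pi_\C$ and $\pi$. Let $J^\sharp$ be the image of the complex structure of $W_\C$.
\end{proof}

\begin{lemma}\label{le:reflect}
Let $O=\Si\times(a,1-a)$ with $0<a<\frac12$. Let $T$ be a cycle that, on a neighbourhood of $O$, is $J^\sharp$-positive off $W$. Suppose that $T_W:=T\res W$ is tangent to the leaves. Then $T\res O$ is a cycle.
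\end{lemma}

\begin{proof}
Write $T=T_W+T_{\rm out}$. Near a point of $O$, choose $J^\sharp$-holomorphic coordinates in which $W=\R^3\subset\C^3$, and let $\iota$ be complex conjugation. Then $\iota_*T_W=T_W$, so
$$
T_{\rm out}-\iota_*T_{\rm out}=T-\iota_*T
$$
is closed. It is also positive, since $\iota$ is antiholomorphic. By Theorem~\ref{thm:reg} it is an analytic curve $Y$ with multiplicities.

The preimage of $\R^3$ in the normalization of $Y$ is a real analytic set with empty interior, and thus a locally finite graph. The current $T_{\rm out}$ is carried by $Y\less\R^3$ and is closed off $\R^3$, so it has constant multiplicity on each face of this graph. Hence $\p T_{\rm out}$ is a locally finite sum of analytic arcs in $W$ with integer multiplicities.

On the other hand, for every test function $h$ we have
$$
\p T_{\rm out}(h\,dx)=-T_W(dh\wedge dx)=0,
$$
because $T_W$ is tangent to the leaves. So every arc with nonzero multiplicity lies in a leaf, and by Lemma~\ref{le:sharp} there is no such arc. Thus $\p T_W=0$ on $O$. Again because $T_W$ is tangent to the leaves, $T_W\res h(x)$ is closed for each smooth $h$ with compact support in $(a,1-a)$. Letting $h$ increase to $1$ proves the lemma.
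\end{proof}

\subsection{The cancellation theorem}

\begin{theorem}\label{thm:cancel}
Let $J$ be $E$-rigid, and let $C_0,C_1$ be homotopic $J$-curves of opposite sign with area in $(E/2,E]$. Then there is an $E$-rigid $J'$ with
$$
Z_E(J')=Z':=Z_E(J)\less(C_0\cup C_1)
$$
and $J'=J$ near $Z'$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:slab} we may assume that $J=J_{\theta_0}$ near a slab $W$ with boundary $C_0\cup C_1$. Set
$$
r^2=y^2+|\xi|^2+\operatorname{dist}(x,[0,1])^2 .
$$
Choose $r_0\le\frac12$ so that $U=\{r\le r_0\}$ is disjoint from $Z'$, so that $J=J_{\theta_0}$ on $U$, and so that $J_\theta$ is tame on $U$ for $|\theta|\le2\de$. Let $V$ be an open neighbourhood of $Z'$ whose closure is disjoint from $U$. Fix $c>0$ such that all curves are $c$-positive for every structure that is sufficiently $C^0$-close to $J$ outside $U$, and pointwise sufficiently close to one of these $J_\theta$ on $U$. For $a>0$ let $W_a\subset W$ be the union of the leaves with $x\le a$ or $x\ge1-a$.

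\MS\NI
{\bf Step 1:} {\it There is $a\in(0,\frac12)$ with the following property. Let $T$ be a $c$-positive cycle of area at most $E$ that is $\widetilde J$-positive off $W_a$, for some $\widetilde J$ with $\|\widetilde J-J\|_{C^0}\le a$. Then $\spt T\subset V\cup\{r<r_0\}$.}

\smallskip
Otherwise, take counterexamples with $a\to0$. Their limit is $J$-positive both off and on $C_0\cup C_1$. So it is supported in $Z_E(J)\subset V\cup\{r<r_0\}$, which contradicts Lemma~\ref{le:cpt}~(i).

\MS
We fix this $a$, and construct the new structure in terms of two further parameters $0<2\eps<\rho\ll r_0$. Let $S^\sharp$ be the coordinate of $J^\sharp$ in the Cayley chart centered at $J$. Let $b(x)$ be a cutoff function supported in $(\frac a2,1-\frac a2)$ and equal to $1$ near $[a,1-a]$. Let $\psi(r)$ be a cutoff function supported in $(\eps,2\rho)$ and equal to $1$ on $[2\eps,\rho]$, with $|r\psi'|$ bounded independently of $\eps$ and $\rho$. Let $\chi_\eps:\Nn\to[0,1]$ be smooth, supported in $\{r<\eps\}$, and equal to $1$ near $W$. Define $J^{\rho,\eps}$ as follows:
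\begin{itemize}
\item on $\{r\le\eps\}$ it is $J_{\theta_\eps}$, where $\theta_\eps=\theta_0-\de\chi_\eps$;
\item elsewhere it has Cayley coordinate $b\psi S^\sharp$, and in particular equals $J$ outside $\{r<2\rho\}$.
\end{itemize}
Then $\pi$ is holomorphic on $U$. We have $|\theta_\eps|\le2\de$ on $U$, and
\begin{equation}\label{eq:neg}
\theta_\eps<0\quad\text{on }\ \Si\times\R .
\end{equation}
Since $S^\sharp$ vanishes along $W^\circ$, the term $b\psi S^\sharp$ is $O(\rho)$ and its first derivative is bounded independently of $\eps$ and $\rho$. From now on $\rho$ is so small that all $J^{\rho,\eps}$ are tame with $c$-positive curves. As $\eps\to0$, these structures converge off $W$ to a smooth structure $J^\rho$ that equals $J^\sharp$ near $\Si\times[a,1-a]$. We may also assume that $\|J^\rho-J\|_{C^0}\le a$.

\MS\NI
{\bf Step 2:} {\it For fixed $\rho$ and sufficiently small $\eps$, each $J^{\rho,\eps}$-curve of area at most $E$ lies in $V$ or in $U$.}

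\smallskip
Let $T$ be a limit of such curves as $\eps\to0$. It is $J^\rho$-positive off $W$. We claim that $T\res W$ is tangent to the leaves. By Lemma~\ref{le:cpt}~(ii), at almost every $p\in W$ the vector $\vec T(p)$ is a nonnegative combination of vectors $v\wedge J_\theta v$ with various $\theta$. By Lemma~\ref{le:model}~(i) we have
$$
(dx\wedge dy)(v,J_\theta v)=|dt(v)|^2 .
$$
But $dx\wedge dy$ vanishes on $\vec T(p)$, which is tangent to $W$. Hence $dt(v)=0$ for every $v$ that occurs, so $\vec T(p)$ lies in $\Lambda^2\ker dt$. This proves the claim.

By Lemma~\ref{le:reflect}, the restriction $T'$ of $T$ to the complement of $\Si\times(a,1-a)$ is a cycle. It is $c$-positive, has area at most $E$, and is $J^\rho$-positive off $W_a$. So Step~1 gives
$$
\spt T\subset W\cup\spt T'\subset V\cup\{r<r_0\}.
$$
Step 2 now follows from Lemma~\ref{le:cpt}~(i), since curves are connected.

\MS
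Choose $\eps=\eps(\rho)$ as in Step~2. The curves in $V$ are $J$-curves, and so are the components of $Z'$. A curve in $U$ has area $\om(C_0)$ times its degree over $\Si$. Since $2\om(C_0)>E$, this degree is one, and the curve is a section of $\pi$. It remains to exclude such sections for small $\rho$. So suppose that $u_\rho$ is a $J^{\rho,\eps(\rho)}$-holomorphic section in $U$ for a sequence $\rho\to0$.

\MS\NI
{\bf Step 3:} {\it A subsequence of $u_\rho$ converges uniformly to a leaf $\Si_{x_0}\subset W$.}

\smallskip
The sections are bounded, and satisfy \eqref{eq:CR} with $\theta=\theta_\eps$ up to an error $O(\rho)(1+|du_\rho|)$. By the Calder\'on--Zygmund inequality they are bounded in $W^{1,4}$. Hence a subsequence converges, weakly in $W^{1,4}$ and uniformly, to a section $u=(t,\xi)$ with $\pbar t=\ov\xi$.

On the open set $G=\{z\in\Si\mid u(z)\notin W\}$, the limit satisfies \eqref{eq:CR} with $\theta=\theta_0$. Off $G$ we have $y=0$ and $\xi=0$, so that $\pbar\xi=0$ almost everywhere there. Therefore
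$$
\Delta y=y,\qquad \Delta x=\theta_0(x)\,\mathbf 1_G .
$$
The first equation gives $y=0$. If $\theta_0(x)$ vanishes somewhere on $\Si$, then $|\theta_0(x)|\le2\de\osc x$ everywhere, since $|\theta_0'|\le2\de$ on $U$. By \eqref{eq:delta}, $x$ is then constant, and equal to $0$ or $1$. Otherwise $\theta_0(x)$ has constant sign, and integrating the second equation shows that $G$ is empty. In both cases $x$ is a constant in $[0,1]$ and $\xi=0$.

\MS\NI
{\bf Step 4:} {\it For small $\rho$ the section $u_\rho$ is $J_{\theta_\eps}$-holomorphic.}

\smallskip
If $x_0\notin[\frac a2,1-\frac a2]$, this holds because $b=0$ near $\Si_{x_0}$. Otherwise $W$ is totally real for $J$ along $\Si_{x_0}$, and $r^2=y^2+|\xi|^2$ nearby. On $\{r>\eps\}$ the structures $J^{\rho,\eps}$ converge uniformly to $J$ and have bounded first derivatives. So the Levi form of $r^2$ differs from the positive form \eqref{eq:levi} by $O(r)+O(\rho)$. Hence $r^2\circ u_\rho$ is strictly subharmonic wherever it exceeds $\eps^2$. By the maximum principle $u_\rho$ lies in $\{r\le\eps\}$, where $J^{\rho,\eps}=J_{\theta_\eps}$.

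\MS
Step 4 contradicts \eqref{eq:neg} and Lemma~\ref{le:model}~(iii). Thus $J'=J^{\rho,\eps(\rho)}$ has $Z_E(J')=Z'$ for small $\rho$. It equals $J$ near $Z'$, and so is $E$-rigid.
\end{proof}

\section{From cancellation to the virtual count}\label{s:count}

\subsection{Induction on the area}
We need standard neighbourhoods for spheres. For $\Si=\C P^1$, let $J_+$ and $J_-$ be the structures on $\Nn$ defined as in \S\ref{ss:model}, but with \eqref{eq:CR} replaced by
\begin{equation}\label{eq:pm}
J_+:\quad \pbar t=0,\ \ \pbar\xi=t\,\Omega,\qquad\qquad J_-:\quad \pbar t=0,\ \ \pbar\xi=\ov t\,\Omega .
\end{equation}
Consider a solution on a branched cover of $\Si$. The function $t$ is constant, and vanishes by Stokes' theorem. Then $\xi=0$, because $K$ has negative degree. So the zero section is the only closed curve in $\Nn$, and its normal operator is $m$-rigid for every $m$.

For $J_+$ the normal operator is complex linear, and defines the holomorphic bundle $\mathcal O(-1)^{\oplus2}$. The segment between the two operators has exactly one noninvertible point, where the crossing is transverse. Hence the zero section has sign $\pm1$ for $J_\pm$. We call an embedded $J$-sphere {\it standard} if it has a neighbourhood on which $J$ is isomorphic to $J_+$ or $J_-$.

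We also use Wendl's super-rigidity theorem \cite[Theorem~A]{We}, combined with the usual transversality results for embeddedness and disjointness (see \cite[\S1]{IP}).

\begin{theorem}\label{thm:We}
Let $\Uu\subset X$ be open. For generic tame $J$ agreeing with a given tame structure outside $\Uu$, every $J$-curve that meets $\Uu$ is embedded and has a normal operator that is $m$-rigid for all $m$. These curves are disjoint from each other and from any given finite set of embedded curves in $X\less\Uu$.
\end{theorem}

The following is a more precise form of Theorem~A.

\begin{theorem}\label{thm:A}
For every $E>0$ there is an $E$-rigid $J$ such that, among the $J$-curves of area at most $E$, homotopic curves have the same sign and all spheres are standard.
\end{theorem}

\begin{proof}
For small $E$ this holds for any fixed $J$, since there are no curves of small area. If it holds for $E$, then it holds for all smaller values. So it suffices to pass from $E$ to $2E$.

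Let $J$ satisfy the claim for $E$. Apply Theorem~\ref{thm:We}, with $\Uu$ the complement of small closed standard neighbourhoods of the spheres of area at most $E$. These neighbourhoods contain no other closed curves. So we obtain a $2E$-rigid structure arbitrarily close to $J$. By Lemma~\ref{le:stable} it still satisfies the claim for $E$, and it has finitely many curves with area in $(E,2E]$.

As long as two of these are homotopic and have opposite signs, remove them by Theorem~\ref{thm:cancel}, applied with $2E$ in place of $E$. This creates no curve of area at most $2E$ and does not change the structure near the remaining ones. So the process terminates. Finally, use Proposition~\ref{prop:normal} to make each remaining sphere with area in $(E,2E]$ standard. Since homotopic curves have equal area, the claim holds for $2E$.
\end{proof}

\subsection{Identification of the counts}\label{ss:B}
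We use the following known properties of Gromov--Witten invariants.

\begin{itemize}
\item[(V1)] If the moduli space of stable maps is an orbifold that is cleanly cut out, then its virtual class is the Euler class of the oriented cokernel bundle. In particular, a finite set of regular embedded curves is counted with signs.
\item[(V2)] Over the space of genus zero stable maps $f$ of degree $k$ to $\C P^1$, the bundle $H^1(f^*\mathcal O(-1)^{\oplus2})$ has Euler number $k^{-3}$ \cite{Vo}. The numbers $n_{0,A}$ are defined by $\GW_{0,A}=\sum_{kB=A}k^{-3}n_{0,B}$.
\item[(V3)] If $A$ is primitive, and the curves of area at most $\om(A)$ are finitely many, embedded, disjoint, and regular, then $n_{g,A}$ is the signed number of curves of genus $g$ in class $A$; see \cite[Theorem~1.5]{Z} and \cite{DW2}.
\end{itemize}

\begin{proof}[Proof of Theorem B]
Let $J$ be as in Theorem~\ref{thm:A}. Since $X$ is simply connected, maps from a closed oriented surface to $X$ are classified up to homotopy by their homology class. So for $\om(A)\le E$ all curves of genus $g$ in class $A$ have the same sign. Their number is therefore $|N_{g,A}|$, where $N_{g,A}$ is their signed count. For primitive $A$, part (i) follows from (V3).

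For $g=0$, every stable map in class $A$ covers a single standard sphere with some degree $k$. The argument after \eqref{eq:pm} shows that the normal operator is injective on nodal covers as well. So these components of the moduli space are cleanly cut out. Eliminating the equation $\pbar t=0$, we reduce the normal operator of a cover $f$ to the injection
$$
\C\longrightarrow H^1(f^*K),\qquad t\mapsto t\,[f^*\Omega]\quad\text{for }J_+,\qquad t\mapsto\ov t\,[f^*\Omega]\quad\text{for }J_- .
$$
These two maps have the same cokernel bundle, and induce opposite orientations on it. By (V1) and (V2), a sphere of sign $\pm1$ therefore contributes $\pm k^{-3}$. Hence $\GW_{0,A}=\sum_{kB=A}k^{-3}N_{0,B}$ whenever $\om(A)\le E$. By induction on the area we obtain $N_{0,A}=n_{0,A}$. This proves (i).

In (ii), the invariants certainly vanish if the moduli spaces are empty. Conversely, suppose that $J$ has a curve of area at most $E$. Choose one of least area, and among those of its class $A$ choose one of least genus $g$. Then the stable maps of genus $g$ in class $A$ are exactly the embedded curves of this genus and class. They are regular and have a common sign, so $\GW_{g,A}\ne0$ by (V1). The same argument applies in genus zero if we start with a sphere of least area.
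\end{proof}

\begin{rmk}\rm
For primitive $A$ the count in Theorem~B is the smallest possible. Indeed, by (V3), any structure whose curves of area at most $\om(A)$ are finitely many, embedded, disjoint, and regular has at least $|n_{g,A}|$ curves of genus $g$ in class $A$. \er
\end{rmk}

\end{document}
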